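\documentclass[12pt,reqno]{amsart}

\usepackage{amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Schr\"odinger maps with large data]
{Schr\"odinger maps with large data: the sharp range of regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial-value problem
\begin{equation*}
\begin{cases}
&\partial_ts=s\times\Delta s\,\text{ on }\,\R^d\times[-T,T];\\
&s(0)=s_0
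\end{cases}
\end{equation*}
for $\mathbb S^2$-valued data of any size in $B^\sigma_{2,q}$, where $d\ge2$, $\sigma>0$, $q<\infty$. The flow is locally Lipschitz if and only if $B^\sigma_{2,q}\subset L^\infty$. If $\sigma=d/2$ and $q>1$ it is continuous, but not uniformly continuous on any open set. If $\sigma<d/2$ there is norm inflation at every smooth datum, except in the conserved space $H^1$.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the initial-value problem for Schr\"odinger maps,
\begin{equation}\label{SM}
\begin{cases}
&\partial_ts=s\times\Delta s\,\text{ on }\,\R^d\times[-T,T];\\
&s(0)=s_0,
\end{cases}
\end{equation}
where $d\geq2$ and $s$ takes values in $\mathbb S^2\subset\R^3$. Ionescu and Kenig \cite{IK1} constructed a Lipschitz flow for data that are close to a constant in $H^\sigma$, $\sigma>(d+1)/2$. We remove the smallness assumption, find the exact range of spaces in which the flow is Lipschitz, and describe what happens outside this range.

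Fix a smooth, radial, nonincreasing function $\eta$ supported in $\{|\xi|\le2\}$ and equal to $1$ in $\{|\xi|\le1\}$. For $k\in\Z$ let $P_{\le k}$ and $P_k$ be the Fourier multipliers with symbols $\eta_{\le k}=\eta(\cdot/2^k)$ and $\eta_k=\eta_{\le k}-\eta_{\le k-1}$. The Besov space $X=B^\sigma_{2,q}$ has the norm
\[
\|f\|_X=\|P_{\le0}f\|_{L^2}+\big\|2^{k\sigma}\|P_kf\|_{L^2}\big\|_{\ell^q(k\ge1)},
\]
so $B^\sigma_{2,2}=H^\sigma$. For $Q\in\mathbb S^2$ let
\[
X_Q=\{f:\R^d\to\mathbb S^2:\ f-Q\in X\},\qquad H^\infty_Q=\bigcap_{m\ge0}H^m_Q,
\]
where $X_Q$ carries the distance $\|f-g\|_X$. A \emph{smooth solution} on an interval $I$ is a solution in $C(I:H^\infty_Q)$. Smooth solutions are unique, and they conserve $\|s-Q\|_{L^2}$ and $\|\nabla s\|_{L^2}$.

\begin{theorem}\label{Main1}
Assume $d\ge2$, $Q\in\mathbb S^2$, $\sigma>0$, $q\in[1,\infty)$, and let $X=B^\sigma_{2,q}$.

(a) Let $\sigma\ge d/2$. Then $H^\infty_Q$ is dense in $X_Q$, and there are open sets $U_T$, increasing to $X_Q$ as $T\downarrow0$, with the following property. Every $s_0\in U_T\cap H^\infty_Q$ generates a smooth solution of \eqref{SM} on $[-T,T]$, and the solution map extends uniquely to a continuous map
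\[
\Phi_T:U_T\to C([-T,T]:X_Q),
\]
whose values are weak solutions. The sets $U_T$ contain a common neighborhood of $Q$. If $\sigma>d/2$, every bounded subset of $X_Q$ lies in some $U_T$.

(b) If $\sigma>d/2$, then $\Phi_T$ is Lipschitz on bounded subsets of $U_T$. If $\sigma=d/2$ and $q=1$, then $\Phi_T$ is locally Lipschitz.

(c) For all other $(\sigma,q)$, uniform continuity fails near every $f\in H^\infty_Q$. More precisely, for any $r>0$ there are $t_n\downarrow0$ and smooth solutions $s_n,s_n'$ on $[0,t_n]$, with data within distance $r$ of $f$, such that
\[
\|s_n(0)-s_n'(0)\|_X\to0,\qquad\inf_n\|s_n(t_n)-s_n'(t_n)\|_X>0.
\]

(d) If $\sigma<d/2$ and $(\sigma,q)\ne(1,2)$, then for every $f\in H^\infty_Q$ there are $t_n\downarrow0$ and smooth solutions $s_n$ on $[0,t_n]$ such that
\[
\|s_n(0)-f\|_X\to0,\qquad\|s_n(t_n)-Q\|_X\to\infty.
\]
\end{theorem}

Thus the flow is locally Lipschitz exactly when $X\subset L^\infty$. With one possible exception, the problem is locally well-posed exactly when $\sigma\ge d/2$. The exception is $H^1$ in dimensions $d\ge3$. There the conservation laws forbid norm inflation and part (c) rules out uniform continuity, but we do not decide whether the flow has a continuous extension. For $d=2$ there is no exception, and part (a) includes maps of infinite energy when $q>2$.

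For small data, the Lipschitz theory of \cite{IK1} was obtained in the range $\sigma>d/2$ by Bejenaru \cite{Be1}, who points out that the large-data problem does not follow from it by rescaling. Small data in $\dot B^{d/2}_{2,1}$ were treated in \cite{IK2}, \cite{Be2} for $d\ge3$ and in \cite{Be3} for $d\ge2$. Global regularity and continuous dependence for small data in $\dot H^{d/2}$ are due to Bejenaru, Ionescu, Kenig, and Tataru \cite{BIKT}, following \cite{BIK}. Global regularity in dimension two under smallness conditions on a critical Besov norm was studied in \cite{Sm}, \cite{Do2}, \cite{DM}. For large data the energy method gives local solutions above the regularity $d/2+1$ (see \cite{SSB}, \cite{DW}, \cite{Mc}). Lower regularities, still above scaling, have been reached for the gauged system in the plane (see \cite{NSU}, \cite{KaKo}) and on tori \cite{TZ}. For discontinuity results on the circle see \cite{JS}.

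The proof has three main ingredients. The first is a lossless $L^4$ estimate for a Schr\"odinger equation with a real drift whose dyadic pieces are uniformly small but not summable (Lemma \ref{linear}). We obtain it from the mass identity for the Littlewood--Paley pieces of the density matrix $z(x)\overline{z(y)}$. The second concerns the linearized equation. We estimate it in the dual of $X$, and return to $X$ using the conserved symplectic form. The third is a collision of $N$ one-dimensional solitons, which moves almost all of the energy to high frequencies and causes the norm inflation.

Several of our tools are borrowed. The proof of bilinear estimates from balance laws goes back to Planchon and Vega \cite{PV}; see \cite{Sm}, \cite{Do1}, \cite{IT}, \cite{TZ} for its use in related problems. Frequency envelopes and frames built scale by scale come from Tao \cite{Tao}, and our frame is a substitute for the caloric gauge used in \cite{BIKT}. The comparison of solutions along paths of data follows Tataru \cite{Tat}. Combining a small dispersion limit with scaling is an idea of Christ, Colliander, and Tao \cite{CCT}. The multisolitons are classical \cite{Tak}, \cite{ZS}, and the concentration of solitons of high order is known for the cubic Schr\"odinger equation \cite{BB}.

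In section \ref{reduc} we reduce parts (a) and (b) to a priori estimates, stated as Theorem \ref{Main2}. Section \ref{notation} introduces the function spaces, and section \ref{estim} contains the main estimates. Theorem \ref{Main2} is proved in section \ref{proof}, and parts (c) and (d) in section \ref{ill}.

\section{Preliminary reductions}\label{reduc}

We write $\|\cdot\|_p$ for the $L^p$ norm in all the variables on which a function depends, and $a_+=\max(a,0)$. The equation is invariant under the scaling $s\mapsto s(\lambda x,\lambda^2t)$, and under $t\mapsto-t$ combined with a reflection of $\R^3$ that fixes $Q$.

We use two classical results. First, for every $d\ge1$ there is an integer $m_0\ge d+10$ such that each $s_0\in H^\infty_Q$ generates a unique local smooth solution, which continues as long as $\|s-Q\|_{H^{m_0}}$ stays bounded (\cite{SSB}, \cite{DW}, \cite{Mc}). Second, smooth solutions are global when $d=1$ (\cite{CSU}, \cite{RRS}). We also need the following form of the energy estimate.

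\begin{lemma}\label{stab}
Let $d\ge1$, $m\ge m_0$ an integer, $h\in(0,1]$, and $\LL=\partial_1^2+h^2(\partial_2^2+\dots+\partial_d^2)$. Assume $s_0\in H^\infty_Q$, $\bar s\in C^1([0,T]:H^\infty_Q)$, and $\|\bar s-Q\|_{L^\infty H^{m+2}}\le R$. If
\[
\delta=\|s_0-\bar s(0)\|_{H^m}+\|\partial_t\bar s-\bar s\times\LL\bar s\|_{L^1H^m}
\]
is small in terms of $m,R,T$, then the solution of $\partial_ts=s\times\LL s$, $s(0)=s_0$, is smooth on $[0,T]$ and $\|s-\bar s\|_{L^\infty H^m}\le C(m,R,T)\delta$. Smooth solutions depend smoothly on parameters if their data do.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{stab}]
The difference $w=s-\bar s$ solves $\partial_tw=s\times\LL w+w\times\LL\bar s$, up to the given error. Assume $\|w\|_{H^m}\le1$. The only terms in $\partial_t\|w\|^2_{H^m}$ that are not controlled by Sobolev product estimates have the form $\int(\partial_is\times\partial_jV')\cdot V$, where $V,V'$ are derivatives of $w$ of order $m$. With $\tau=s\times\partial_is$, the integrand equals
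\[
(\tau\cdot\partial_jV')(s\cdot V)-(\tau\cdot V)(s\cdot\partial_jV').
\]
Differentiating $2\bar s\cdot w+|w|^2=0$ gives $\|s\cdot V\|_{H^1}+\|s\cdot V'\|_{H^1}\les\|w\|_{H^m}$. After an integration by parts these terms are $O(\|w\|_{H^m}^2)$, and Gronwall's inequality applies.

In particular, solutions are locally Lipschitz in parameters, with values in every $H^m$. A derivative $W$ of $s$ in the parameters satisfies $\partial_tW=s\times\LL W+W\times\LL s+f$ and $s\cdot W=f'$, where $f,f'$ are quadratic in parameter derivatives of lower order. The same estimate, applied to differences of $W$, shows inductively that $W$ is locally Lipschitz.
\end{proof}

The derivative of a family of solutions satisfies the linearized equation
\begin{equation}\label{lin}
\partial_tw=\sum_j\partial_j(s\times\partial_jw+w\times\partial_js),\qquad s\cdot w=0.
\end{equation}
For $K\in\Z$ we define the seminorm
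\[
[f]_K=\sup_{k\in\Z}\ \min(1,2^{(k-K)/8})\,2^{kd/2}\|P_kf\|_2=[f(2^{-K}\cdot)]_0 .
\]

\begin{theorem}\label{Main2}
Fix $N\ge1$, and let $\ep>0$ be sufficiently small. Assume that $s$ is a smooth solution on a compact interval $I\ni0$, with $|I|\le\ep$ and $[s(0)]_0\le\ep^2$. Let $w\in C(I:H^\infty)$ solve \eqref{lin}, and set
\[
\bar c_k=\sum_{j\in\Z}\min(2^{(k-j)/8},2^{N(j-k)})\,2^{jd/2}\|P_js(0)\|_2 .
\]

(a) For all $k\in\Z$,
\[
\|P_ks\|_{L^\infty L^2}+2^{k/2}\sup_y\|P_ks\|_{L^2(B(y,1)\times I)}\les2^{-kd/2}\bar c_k .
\]

(b) For $t\in I$ we have $\|w(t)\|_2\les\|w(0)\|_2$.

(c) Assume $\sigma>d/2$ or $(\sigma,q)=(d/2,1)$. Assume also that $\sigma\le N$, that $\ep$ is small in terms of $\sigma,q$, and that $\big\|2^{k\sigma}\|P_ks(0)\|_2\big\|_{\ell^q(k\ge0)}\le\ep^2$. Then, with $X'=B^{-\sigma}_{2,q'}$,
\[
\|w(t)\|_{X'}\les\|w(t')\|_{X'}\qquad\text{for all }t,t'\in I.
\]
The implicit constants are independent of $\ep$.
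\end{theorem}

\begin{proof}[Proof of Theorem \ref{Main1} (a) and (b)]
Fix $\Pi\in C_c^\infty(\R^3;\R^3)$ with $\Pi(y)=y/|y|$ for $1/2\le|y|\le2$. If $g-Q\in L^2$ and $|g|\les1$, then summing the differences $\Pi(P_{\le j}g)-\Pi(P_{\le j-1}g)$ gives, for every $m$,
\begin{equation}\label{moser}
\|P_k\Pi(g)\|_2\les_m\sum_j2^{-m(k-j)_+}\|P_jg\|_2 .
\end{equation}
If $|f|=1$ and $f-Q\in L^2$, then expanding the square and using Bernstein's inequality gives
\begin{equation}\label{var}
1-|P_{\le j}f(x)|^2=P_{\le j}\big(|f-P_{\le j}f(x)|^2\big)(x)=O([f]_j^2).
\end{equation}
For $f\in X_Q$ we have $[f]_j\to0$ as $j\to\infty$, uniformly on bounded sets if $\sigma>d/2$. So $\Pi(P_{\le j}f)\in H^\infty_Q$ for large $j$. These maps converge to $f$ in $L^2$, and hence in $X$ by \eqref{moser}.

Fix a value $\ep_0$ for which Theorem \ref{Main2} (a), (b) hold with $N=m_0$, and fix $\delta_0\ll\ep_0^2$. Let $K$ be the largest integer with $T\le\ep_04^{-K}$, and define
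\[
U_T=\{f\in X_Q:[f]_K<\delta_0\},\qquad V_T=\{f\in H^\infty_Q:[f]_K\le\ep_0^2\}.
\]
The sets $U_T$ have the stated covering properties. By scaling, Theorem \ref{Main2} (a) and mass conservation bound the $H^{m_0}$ norm of solutions with data in $V_T$. These solutions therefore exist on $[-T,T]$.

If a family of data in $V_T$ is bounded in $X_Q$, then so is the family of the maps $s(t)$, $|t|\le T$. If moreover $\|(1-P_{\le j})s_0\|_X\to0$ uniformly, the same is true of $s(t)$. For $\sigma\le m_0$ both claims follow from Theorem \ref{Main2} (a) and Young's inequality. For $\sigma>m_0$, the $H^{m_0}$ bound makes $[s(t)]_{K'}$ uniformly as small as we wish when $K'$ is large. We then apply Theorem \ref{Main2} (a), with $N=\sigma$, on finitely many consecutive intervals.

Next we show that for $f,f'\in U_T\cap H^\infty_Q$,
\begin{equation}\label{L2lip}
\|\Phi_T(f)-\Phi_T(f')\|_{L^\infty L^2}\les\|f-f'\|_2\qquad\text{if }\ \|f-f'\|_2\le\delta_02^{-Kd/2}.
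\end{equation}
Choose $j\ge K$ with $\|f-f'\|_2\approx\delta_02^{-jd/2}$. For $j'$ very large, let $g_\lambda$ be the polygonal path with vertices
\[
f,\ P_{\le j'}f,\ P_{\le j'-1}f,\ \dots,\ P_{\le j}f,\ P_{\le j}f',\ \dots,\ P_{\le j'}f',\ f'.
\]
Its length in $L^2$ is $O(\|f-f'\|_2)$. By \eqref{var} and Bernstein's inequality, $[g_\lambda]_K+\big||g_\lambda|-1\big|\les\delta_0$. So $\Pi(g_\lambda)\in V_T$ by \eqref{moser}, and \eqref{L2lip} follows by integrating Theorem \ref{Main2} (b) along this path.

Consequently, if smooth data converge in $X$ to a point of $U_T$, the solutions converge in $C([-T,T]:X_Q)$. This defines the continuous extension. Since $X\subset H^{3/4}$, we can pass to the limit in $\partial_ts=\dv(s\times\nabla s)$. Part (a) is proved.

In part (b) the space $X$ is an algebra. By density and the bounds above, it suffices to compare smooth data $f,f'\in U_T$ that are close in $X$ and lie in a given bounded set (if $\sigma>d/2$) or near a given point (if $\sigma=d/2$). The path $f_\lambda=\Pi(f+\lambda(f'-f))$ satisfies $\|\partial_\lambda f_\lambda\|_X\les\|f-f'\|_X$ and stays in $V_T$. Hence it suffices to prove, for the solutions $s$ with data $f_\lambda$, that solutions of \eqref{lin} obey
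\begin{equation}\label{Xlin}
\|w(t)\|_X\les\|w(0)\|_X .
\end{equation}

After one fixed rescaling, all the maps $s(t)$ satisfy the smallness hypotheses of Theorem \ref{Main2} (c). For $\sigma>d/2$ this holds because they are bounded in $X_Q$. For $(\sigma,q)=(d/2,1)$ it holds because $(\bar c_k)$ is close in $\ell^1$ to a fixed summable sequence. Subdividing the time interval, we may assume that Theorem \ref{Main2} (c) applies on $[0,t]$.

If $w,w'$ solve \eqref{lin}, then $\int s\cdot(w\times w')\,dx$ is constant. Indeed, $\partial_ts\cdot(w\times w')=0$, and
\[
\int s\cdot(\partial_tw\times w')\,dx=\int\big[\nabla w\cdot\nabla w'+(s\cdot\Delta s)\,w\cdot w'\big]dx
\]
is symmetric in $w,w'$. Given $\varphi\in H^\infty$, let $w'$ solve \eqref{lin} with $w'(t)=s(t)\times\varphi$. Such a solution exists by Lemma \ref{stab}, applied to the data $\Pi(s(t)+\lambda s(t)\times\varphi)$. Multiplication by $s$ is bounded on $X$, and so on $X'$. Therefore
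\[
\Big|\int w(t)\cdot\varphi\Big|=\Big|\int(s(0)\times w(0))\cdot w'(0)\Big|\les\|w(0)\|_X\|w'(t)\|_{X'}\les\|w(0)\|_X\|\varphi\|_{X'},
\]
which gives \eqref{Xlin}.
\end{proof}

\section{Notation and preliminary lemmas}\label{notation}

Let $\psi\neq0$ be a real, even Schwartz function with $\widehat\psi$ supported in $\{|\xi|\le2^{-10}\}$. Let $\phi=c\,\psi^2*\langle x\rangle^{-d-1}$ with $\int\phi=1$, so that $|\nabla\phi|\les\phi\approx\langle x\rangle^{-d-1}$. Set
\[
\phi_k=2^{kd}\phi(2^k\cdot),\qquad M_kf=\phi_k*|f|.
\]
Then $M_jM_kf\approx M_{\min(j,k)}f$ and $(M_kf)^2\le M_k|f|^2$. If $f$ has frequencies $\les2^k$, then $|\nabla^\nu f|\les2^{\nu k}M_kf$.

We call $f\ge0$ \emph{$k$-moderate} if $f(y)\le C\langle2^k(x-y)\rangle^Cf(x)$. The functions $M_jf$, $j\le k$, are $k$-moderate, and so are their sums, products, and powers. A $k$-moderate function satisfies $f\les M_kf$, and it dominates its own averages against rapidly decreasing kernels of width at most $2^{-k}$.

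For $k\ge1$ we use a smooth partition of unity to write $\eta_k=\sum_{\alpha\in\mathcal C_k}\chi_\alpha$, where $\chi_\alpha\ge0$ is supported in a ball $B(\xi_\alpha,2^{k-8})$ with $2^{k-1}\le|\xi_\alpha|\le2^{k+1}$. These families are dilates of one finite family, which is invariant under $\xi\mapsto-\xi$. The family $\mathcal C_0$ consists of the single function $\eta$. Let $\widetilde\chi_\alpha$ be a bump function equal to $1$ on the ball that supports $\chi_\alpha$ and supported in the doubled ball. If $k\ge1$ and $\widehat z$ is supported in the doubled ball, then
\begin{equation}\label{flux}
\big|\phi_k*\im(\bar z\nabla z)-\xi_\alpha M_k|z|^2\big|\le2^{k-6}M_k|z|^2 .
\end{equation}
This follows by applying Plancherel's theorem to $\psi(2^k(y-\cdot))z$ and averaging in $y$.

Fix an interval $I$ with $|I|\le1$, and extend functions on $\R^d\times I$ by zero. For $l\in\Z$ let $\D_l$ be the set of integrable functions $\rho\ge0$ on $\R^d\times I$ for which there are a unit vector $\omega$ and a vector field $p$ such that
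\[
|p|\le2^{l+4}\rho,\qquad p\cdot\omega\ge2^{l-4}\rho,
\]
and $\partial_t\rho+\dv p$ is a measure on $\R^{d+1}$ of total variation at most $1$. Thus $\rho$ is a density that moves with speed about $2^l$, and $\|\rho\|_{L^\infty L^1}\le1$. An \emph{atom of type $l$} is a function $\rho^{1/2}$ with $\rho\in\D_l$ and $\|\rho\|_2\le2^{l(d-2)/2}$. Both conditions on $\rho$ are preserved by spatial translations and by $M_j$.

Let $\theta_*=d/2-1/4$. For $\theta\in\{0,\theta_*\}$ and $k\in\Z$ define
\[
\|f\|_{S_k^\theta}=\inf\sum_n\lambda_n\max\big(2^{\theta(l_n-k)},2^{(k-l_n)/2}\big),\qquad S_k=S_k^{\theta_*},
\]
where the infimum runs over all bounds $|f|\le\sum\lambda_n\rho_n^{1/2}$ with $\lambda_n\ge0$ and $\rho_n^{1/2}$ an atom of type $l_n$. The norms with indices $k$ and $k+1$ are equivalent. By Minkowski's inequality,
\begin{equation}\label{Sprop}
\begin{gathered}
\|f\|_{L^\infty L^2}\le\|f\|_{S^0_k}\le\|f\|_{S_k},\qquad\|(M_j|f|^2)^{1/2}\|_{S_k^\theta}\le\|f\|_{S_k^\theta},\\
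\|f\|_{S^\theta_k}\le2^{\theta(l-k)}\|f\|_{S^\theta_l}\quad\text{if }l\ge k .
\end{gathered}
\end{equation}
If $f$ has frequencies $\les2^k$ and $t_0\in I$, the choice $\rho=M_k|f|^2$, $p=2^k\rho\,\omega$ shows that
\begin{equation}\label{crude}
\|f\|_{S_k}\les(1+2^k|I|^{1/2})\big(\|f(t_0)\|_2+\|\partial_tf\|_{L^1(I:L^2)}\big).
\end{equation}

For $k\ge0$ we measure source terms in the norm
\begin{multline*}
\|F\|_{Y_k}=\inf_{F=F_1+F_2+F_3}\Big\{\|F_1\|_{L^1L^2}+2^{k(d-2)/4}\|F_2\|_{4/3}\\
+\sum_{\mu=0}^k\sup_{\rho\in\D_k}\int|F_3|(M_\mu\rho)^{1/2}\,dxdt\Big\}.
\end{multline*}
This norm is monotone in $|F|$, and $\|M_jF\|_{Y_k}\le\|F\|_{Y_k}$.

\begin{lemma}\label{transport}
If $\rho\in\D_l$, $\rho'\in\D_{l'}$, $|l-l'|\ge10$, and $j\in\Z$, then
\begin{equation}\label{trans}
\int\rho\,M_j\rho'\,dxdt\les2^{j(d-1)-\max(l,l')}.
\end{equation}
Also, $\|f\|_{L^2(B(y,1)\times I)}\les2^{-k/2}\|f\|_{S_k}$ for all $y$ and $k$.
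\end{lemma}

\begin{proof}[Proof of Lemma \ref{transport}]
Let $l>l'$, and let $\omega$ be the direction of $\rho$. By mollification we may assume that the densities and fluxes are smooth and compactly supported in time. We integrate over $\R$ the time derivative of
\[
\iint\arctan(2^j\omega\cdot(x-y))\,\rho(x,t)\rho'(y,t)\,dxdy.
\]
The source terms contribute $O(1)$, and $\omega\cdot[p(x)\rho'(y)-\rho(x)p'(y)]\ge2^{l-5}\rho(x)\rho'(y)$. Since $\phi_j(x)\les2^{jd}\langle2^j\omega\cdot x\rangle^{-2}$, this gives \eqref{trans}. The same computation with $y$ fixed and $j=0$ gives $\int_{B(y,1)\times I}\rho\les2^{-l}$, which implies the second claim.
\end{proof}

\begin{lemma}\label{bilinear}
Assume that $f$ is $j$-moderate. If $j\le k$, then
\begin{align}
\|fg\|_2&\les2^{(j(d-1)-k)/2}\|f\|_{S_j}\|g\|_{S^0_k},\label{bil1}\\
\|fg\|_2&\les2^{k(d-2)/2}\|f\|_{S^0_j}\|g\|_{S_k}.\label{bil2}
\end{align}
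If $j\in\Z$ and $k\ge0$, then
\begin{equation}\label{bil3}
\|fh\|_{Y_k}\les(1+(k-j)_+)\,2^{((d-1)\min(j,k)-\max(j,k))/2}\|f\|_{S_j}\|h\|_2 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bilinear}]
Since $f\les(M_jf^2)^{1/2}$, it suffices to treat $f=(M_j\rho)^{1/2}$, where $\rho^{1/2}$ is an atom of type $l$, and an atom $g$ of type $l'$, with the norms replaced by the corresponding weights. If $|l-l'|\ge10$, then \eqref{trans} gives
\[
\|fg\|_2\les2^{(j(d-1)-k)/2}\,2^{(k-l')/2}.
\]
Otherwise H\"older's inequality bounds $\|fg\|_2$ by a multiple of
\[
2^{l(d-2)/2}=2^{(j(d-1)-k)/2}\,2^{(l-j)(d-1)/2}\,2^{(k-l)/2}=2^{k(d-2)/2}\,2^{(l-k)(d-2)/2}.
\]
Since $\theta_*\ge(d-1)/2$, this proves \eqref{bil1} and \eqref{bil2}.

For \eqref{bil3} let $\|h\|_2=1$. If $|l-k|<10$, we use the second component of $Y_k$ and get the bound $2^{k(d-2)/2}$. Otherwise we use the third component and \eqref{trans}, and get the bound $\sum_{\mu=0}^k2^{((d-1)\min(j,\mu)-\max(l,k))/2}$. Both are acceptable, because the weight of $f$ is at least $\max(2^{(l-j)(d-1)/2},2^{(j-l)/2})$.
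\end{proof}

\section{Linear and nonlinear estimates}\label{estim}

Throughout this section $\ep$ is small, $t_0\in I$, $|I|\le\ep$, and $s$ is a smooth solution on $I$. We write $s_j=P_js$ and $s_{\le j}=P_{\le j}s$, and we assume
\begin{equation}\label{boot}
c_j:=2^{jd/2}\|s_j\|_{S_j}\le\ep\max(1,2^{-j/8})\qquad\text{for all }j\in\Z.
\end{equation}

Let $a_i=M_is_i$ for $i<-10$. For $i,j\ge-10$ let
\[
a_i=\sum_{l=i}^{i+5}M_is_l+\sum_{l>i}2^{l-i}M_i|s_l|^2,\qquad b_j=\sum_{l\le j}b_{j,l},\qquad b_{j,l}=2^{7(l-j)/8}a_l .
\]
For $l>i\ge-10$ we have $(M_i|s_l|^2)^{1/2}\les\ep2^{(i-l)d/2}$. So \eqref{Sprop} bounds the $S_i$ norm of $M_i|s_l|^2$ by $C\ep^22^{-id/2}2^{(i-l)(d/2+1/4)}$. It follows that $b_{j,i}$ is $i$-moderate and
\begin{equation}\label{bj}
\|b_{j,i}\|_{S_i}\les\ep2^{-id/2}2^{3(i-j)/4},\qquad b_j\les\ep,\qquad\sum_{l=-10}^j2^lb_l\les2^jb_j .
\end{equation}
For $j\ge-10$ and $\nu\ge0$ we have
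\begin{equation}\label{low}
\big||s_{\le j}|-1\big|+2^{-(\nu+1)j}|\nabla^{\nu+1}s_{\le j}|+2^{-(\nu+2)j}|\nabla^\nu\partial_ts_{\le j}|\les b_j .
\end{equation}
The bound on the second term is immediate. For the first term use the identity in \eqref{var} and $|s-s_{\le j}|^2\le\sum_{l>j}2^{l-j}|s_l|^2$. For the third, write $\partial_ts_{\le j}=\dv P_{\le j}(s\times\nabla s)$. Only $s_{\le j+5}\times\nabla s_{\le j+5}$ and terms $s_l\times\nabla s_{l'}$ with $l,l'>j$ and $|l-l'|\le3$ contribute.

We now construct frames. A \emph{frame} for a map $n$ into $\mathbb S^2$ is a field $e=(v+\ii\,n\times v)/\sqrt2$, where $v\perp n$ is a unit vector. Dot products are extended bilinearly to $\C^3$. The connection form $\A=-\ii\,\bar e\cdot de$ is real, and
\begin{equation}\label{frame}
\begin{gathered}
de=\ii\A e-(e\cdot dn)n,\qquad\partial_a\A_b-\partial_b\A_a=\Omega_{ab}:=n\cdot(\partial_an\times\partial_bn),\\
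e\cdot(y\times y')=\ii\big[(n\cdot y)(e\cdot y')-(n\cdot y')(e\cdot y)\big].
\end{gathered}
\end{equation}
We define frames $e_j$ for $n_j=\Pi(s_{\le j})$, $j\ge-10$, with connection forms $\A^j=(\A^j_t,\A^j_x)$.

For $n=n_{-10}$ the form $\Omega$ is closed, integrable in $x$, and satisfies $|\nabla^\nu\Omega|\les b_{-10}^2$. The form $\A^{-10}_b=\sum_{a=1}^d\Delta^{-1}\partial_a\Omega_{ab}$, $b\in\{t,1,\dots,d\}$, has differential $\Omega$. Since $\R^d\times I$ is contractible, it is the connection form of a frame $e_{-10}$. By \eqref{bj}, for $j\le-10$,
\begin{equation}\label{base}
|P_j\A^{-10}|\les2^{-j}M_jb_{-10}^2\les2^{-j}\Big(\sum_{i\le-10}\ep2^{3i/4}2^{-(i-j)_+d/2}\Big)^2\les\ep^22^{j/2}.
\end{equation}
For $j>-10$ we have $|P_j\A^{-10}|\les2^{-2j}b_{-10}^2$.

For $j>-10$ we obtain $e_j$ from $e_{j-1}$ by parallel transport along $\Pi(s_{\le j-1}+\lambda s_j)$, $\lambda\in[0,1]$. Then $\A^j_b-\A^{j-1}_b=\int_0^1\Omega_{\lambda b}\,d\lambda$, and \eqref{low} gives
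\[
|\nabla^\nu(\A^j_x-\A_x^{j-1})|\les2^{(\nu+1)j}b_j^2,\qquad|\A^j_t-\A^{j-1}_t|\les2^{2j}b_j^2 .
\]
Summing with the help of \eqref{bj}, we get
\begin{equation}\label{conn}
|\A^j_t|+|\nabla\A^j_x|+|\A^j_x|^2\les2^{2j}b_j^2+\ep^2,\qquad|\nabla e_j|\les\ep2^j .
\end{equation}
Finally, for $j\in\Z$ let $A^j=-2P_{\le j}\A_x^{\max(j,-10)}$ and $A_j=A^j-A^{j-1}$. For $j\le-10$ the field $A_j$ obeys \eqref{base}. For $j>-10$ the bounds above give
\begin{equation}\label{Aj}
|A_j|=2\big|P_{\le j}(\A^j_x-\A^{j-1}_x)+P_j\A^{j-1}_x\big|\les2^jb_j^2 .
\end{equation}

\begin{lemma}\label{split}
Let $k\ge0$ and $\Lambda_j=\max(1,2^{-j/2})$. Then $A^{k-10}=\sum_{j\le k-10}A_j'+A''$, where $A_j'$ is real and has frequencies at most $2^{j+2}$, and
\begin{gather}
\|A''\|_2\les\ep^22^{-kd/2},\qquad\|A'_j\|_\infty\les\ep^22^j\Lambda_j,\nonumber\\
\int|A_j'|\,M_\mu\rho\,dxdt\les\ep^22^{-k}\Lambda_j2^{-(j-\mu)_+/2}\qquad(\rho\in\D_k,\ \mu\ge0).\label{Aprime}
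\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{split}]
We bound each $b_{j,i}$ by a sum of terms $\lambda_n(M_i\rho_n)^{1/2}$, and separate the atoms with $|l_n-k|\ge10$ from the others. This gives $b_j\le b_j'+b_j''$. By \eqref{bj} and \eqref{trans}, for all $\mu\in\Z$ and $\rho\in\D_k$,
\[
\|b_j'(M_\mu\rho)^{1/2}\|_2\les\ep2^{-k/2}\sum_{i\le j}2^{3(i-j)/4}2^{-i/2}2^{-(i-\mu)_+/2}\les\ep2^{-(j+k)/2}2^{-(j-\mu)_+/4}.
\]
The remaining atoms have weight about $2^{\theta_*(k-i)}$ in $S_i$, so
\[
\|b_j''\|_{L^\infty L^2}+2^{-k(d-2)/4}\|b_j''\|_4\les\ep2^{-kd/2}2^{(k-j)/4}.
\]
For $j>-10$ let $A'_j=P_{\le j+1}(\mathbf 1_{\{b_j'\ge b_j''\}}A_j)$. By \eqref{Aj} we have $\|A'_j\|_\infty\les\ep^22^j$ and $|A_j'|\les2^jM_j(b_j')^2$, which gives \eqref{Aprime}. Also
\[
\|A_j-A_j'\|_2\les2^j\|b''_j\|_4^2\les\ep^22^{-kd/2}2^{(j-k)/2},
\]
and these errors add up to $A''$. For $j\le-10$ let $A_j'=A_j$. By \eqref{base}, the integral in \eqref{Aprime} is then at most a multiple of
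\[
2^{-j}\int b_{-10}^2M_j\rho\les\ep^22^{-j}\big(2^{-k}2^{j/2}+2^{jd}2^{-k(d-1/2)}\big)\les\ep^22^{-k}\Lambda_j.\qedhere
\]
\end{proof}

The next lemma is our main linear estimate.

\begin{lemma}\label{linear}
Let $k\ge0$ and $\alpha\in\mathcal C_k$. Assume that $z:I\to L^2$ is Lipschitz, that $\widehat z$ is supported in the support of $\widetilde\chi_\alpha$, and that
\[
(\partial_t+A^{k-10}\cdot\nabla-\ii\Delta)z=F.
\]
Then $\|z\|_{S_k}\les\|z(t_0)\|_2+\|F\|_{Y_k}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{linear}]
Let $Z=2^{-k(d-2)/4}\|z\|_4$. We will prove the same bound for $Z$. Since $\|A''\cdot\nabla z\|_{Y_k}\les\ep^2Z$, we may replace $A^{k-10}$ by $A=\sum A_j'$.

\emph{Step 1: the mass identity.} We have
\[
\partial_t|z|^2+\dv\big(A|z|^2+2\im(\bar z\nabla z)\big)=g:=2\re(\bar zF)+(\dv A)|z|^2 .
\]
Let $E^2=\|z(t_0)\|_2^2+\|g\|_1$. Then $\|z\|_{L^\infty L^2}\le E$ and $M_k|z|^2\in CE^2\D_k$. For $k\ge1$ the latter follows from \eqref{flux} and $|A|\les\ep^22^k$. For $k=0$, all first derivatives of $M_0|z|^2$ are $O(E^2)$ in $L^1(\R^d\times I)$, and we may take $p=\omega M_0|z|^2$. Hence $\|z\|_{S_k}\les E+Z$. Using $|\dv A_j'|\les2^jM_jA_j'$ and \eqref{Aprime}, we find $\|g\|_1\les\|F\|_{Y_k}(E+Z)+\ep^2E^2$. Thus
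\[
E^2\les\|z(t_0)\|_2^2+\|F\|_{Y_k}(E+Z),
\]
and it suffices to prove
\begin{equation}\label{Zgoal}
Z\les E+\|F\|_{Y_k}.
\end{equation}
For $k=0$ this follows from Bernstein's inequality, so assume $k\ge1$.

\emph{Step 2: the density matrix.} Let $\gamma(x,y)=z(x)\overline{z(y)}$. For $\beta\in\mathcal C_\mu$, $0\le\mu\le k$, let $\gamma_\beta=T_\beta\gamma$, where
\[
T_\beta=\chi_\beta(D_x+D_y),\qquad T_\beta\gamma(x,y)=\int\check\chi_\beta(h)\gamma(x-h,y-h)\,dh .
\]
These pieces add up to $\gamma$. With $B=\sum_{j\le\mu-10}A_j'$ we have
\[
\big(\partial_t+B(x)\cdot\nabla_x+B(y)\cdot\nabla_y-\ii\Delta_x+\ii\Delta_y\big)\gamma_\beta=G_\beta(x,y)+\overline{G_{-\beta}(y,x)},
\]
where $-\beta$ labels the reflected cutoff and
\begin{equation}\label{Gbeta}
G_\beta=T_\beta(F\otimes\bar z)-[T_\beta,B(x)]\cdot\nabla_x\gamma-\sum_{j>\mu-10}T_\beta\big(A'_j(x)\cdot\nabla_x\gamma\big).
\end{equation}
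So $|\gamma_\beta|^2$ satisfies a continuity equation, whose fluxes in $x$ and $y$ are
\[
B(x)|\gamma_\beta|^2+2\im(\bar\gamma_\beta\nabla_x\gamma_\beta),\qquad B(y)|\gamma_\beta|^2-2\im(\bar\gamma_\beta\nabla_y\gamma_\beta).
\]
Call its source $g_\beta$. Since $\gamma_{-\beta}(y,x)=\overline{\gamma_\beta(x,y)}$,
\begin{equation}\label{gbeta}
\sum_{\beta\in\mathcal C_\mu}\|g_\beta\|_1\les\sum_{\beta\in\mathcal C_\mu}\Big(\|\gamma_\beta G_\beta\|_1+\big\|\dv B(x)\,|\gamma_\beta|^2\big\|_1\Big).
\end{equation}
Define
\[
E_\mu^2=\sum_{\beta\in\mathcal C_\mu}\big(\|\gamma_\beta(t_0)\|_2^2+\|g_\beta\|_1\big),\quad\mathcal E^2=\sum_{\mu=0}^kE_\mu^2,\quad R_\mu=\sum_{\beta\in\mathcal C_\mu}M_\mu\|\gamma_\beta\|_{L^2_y}^2 .
\]
Integrating the continuity equation in $y$ and using \eqref{flux}, we see that $M_k\|\gamma_\beta\|^2_{L^2_y}\in CE_\mu^2\D_k$. By \eqref{Aprime},
\begin{equation}\label{AR}
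\int(|A_j'|+M_jA_j')R_\mu\,dxdt\les\ep^22^{-k}\Lambda_j2^{-(j-\mu)_+/2}E_\mu^2 .
\end{equation}
By Plancherel's theorem in $y$, the function $x\mapsto\|\gamma_\beta\|^2_{L^2_y}$ has frequencies $\les2^\mu$. Therefore
\[
\|\gamma_\beta\|_{L^2_y}+2^{-k}\|\nabla_x\gamma_\beta\|_{L^2_y}\les R_\mu^{1/2},
\]
and the right-hand side is $\mu$-moderate.

\emph{Step 3: the bound on $\mathcal E$.} The commutator in \eqref{Gbeta} involves only the pieces of $\gamma$ of levels $\nu$ with $|\nu-\mu|\le2$. Its $L^2_y$ norm is bounded by a multiple of
\[
\sum_{j\le\mu-10}2^{k+j-\mu}M_jA_j'\sum_{|\nu-\mu|\le2}R_\nu^{1/2}.
\]
By \eqref{AR}, it contributes at most $C\ep^2\sum_{|\nu-\mu|\le2}E_\mu E_\nu$ to \eqref{gbeta}. So does the term with $\dv B$. The $j$th term of the sum in \eqref{Gbeta} involves only levels $\nu\le j+12$, and level $\nu$ contributes at most a multiple of
\[
2^k\int|A_j'|R_\mu^{1/2}R_\nu^{1/2}\les\ep^22^{-(j-\mu)_+/4}2^{-(j-\nu)_+/4}E_\mu E_\nu .
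\]
The sum over $j\ge\max(\mu,\nu)-12$ is $O(\ep^22^{-|\mu-\nu|/4}E_\mu E_\nu)$. After summation in $\mu$ and $\nu$, all these terms are $O(\ep^2\mathcal E^2)$.

It remains to treat $F=F_1+F_2+F_3$. For $1<p<\infty$, at each time,
\[
\Big\|\Big(\sum_\beta\|T_\beta(f\otimes\bar z)\|^2_{L^2_y}\Big)^{1/2}\Big\|_{L^p_x}\les\|f\|_{L^p}\|z\|_{L^2},
\]
where $\beta$ runs over all levels. This is the Littlewood--Paley inequality for the $L^2_\zeta$-valued function $e^{\ii x\cdot\zeta}f(x)\widehat{\bar z}(\zeta)$. We apply it to $F_1$ and $z$ with $p=2$, and to $F_2$ and $z$ with $p=4/3$ and $p=4$. For $F_3$ we use $\|\gamma_\beta T_\beta(F_3\otimes\bar z)\|_1\les E\int|F_3|R_\mu^{1/2}$. Altogether,
\begin{equation}\label{calE}
\mathcal E^2\les E^4+E\|F\|_{Y_k}(E^2+EZ+\mathcal E).
\end{equation}

\emph{Step 4: the bound on $Z$.} We claim that for $\beta\in\mathcal C_\mu$,
\begin{equation}\label{rel}
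\iiint\phi_\mu(x-y)|\gamma_\beta|^2\,dxdydt\les2^{\mu(d-2)}E_\mu^2 .
\end{equation}
For $\mu=0$ this holds because $|I|\le1$. For $\mu\ge1$ let $\omega=\xi_\beta/|\xi_\beta|$, and test the continuity equation with $\arctan(2^\mu\omega\cdot(x-y))$. On each plane $x-y=h$, Plancherel's theorem gives
\[
\int\im\big(\bar\gamma_\beta\,\omega\cdot(\nabla_x+\nabla_y)\gamma_\beta\big)\ge2^{\mu-2}\int|\gamma_\beta|^2 .
\]
Since $|B|\les\ep^22^\mu$, the claim follows.

At a fixed time, for two symbols $p,p'$, let
\begin{align*}
H(p,p')&=\iint\check p'(x-y)\,\bar\gamma\ p(D_x+D_y)\gamma\,dxdy\\
&=\iiint\check p(h)\check p'(h')\,z(x-h)z(x-h')\overline{z(x)z(x-h-h')}\,dxdhdh' .
\end{align*}
This form is symmetric, and $H(\eta_{\le\mu},\eta_{\le\mu})\to\|z\|_{L^4}^4$ as $\mu\to\infty$. Hence
\[
\|z\|^4_{L^4}=H(\eta,\eta)+\sum_{\mu\ge1}H(\eta_\mu,\eta_{\le\mu}+\eta_{\le\mu-1}).
\]
We have $\eta_\mu\les\sum_{|\nu-\mu|\le1}\sum_{\beta\in\mathcal C_\nu}\chi_\beta^2$, and similarly for $\eta$. Plancherel's theorem on the planes $x-y=h$ and \eqref{rel} now give $Z^4\les\mathcal E^2$. Together with \eqref{calE}, this proves \eqref{Zgoal}.
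\end{proof}

We turn to the linearized equation. Let $w\in C(I:H^\infty)$ solve \eqref{lin}. We write $w=\sum w_l$ in one of two ways. In the \emph{homogeneous} decomposition $w_l=P_lw$ for all $l\in\Z$. In the \emph{inhomogeneous} one $w_l=P_lw$ for $l\ge1$, $w_0=P_{\le0}w$, and $w_l=0$ for $l<0$.

\begin{lemma}\label{nonlinear}
Let $(\theta,\kappa)$ be $(\theta_*,(d-1)/2)$ or $(0,0)$, and let $W_l=\|w_l\|_{S^\theta_l}$. For $k\ge1$, and also for $k=0$ in the inhomogeneous case, we have $W_k\les\|w_k(t_0)\|_2+\mathcal R_k$, where
\[
\mathcal R_k=\ep\sum_{|l-k|\le30}W_l+\sum_{j>k-10}2^{(k-j)(d/2-\theta)}c_j\sum_{l\le j+20}2^{\kappa(l-j)}W_l .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{nonlinear}]
Let $k'=k-10$, and drop the index $k'$ from $n,e,b,\A,A$. Fix $\alpha\in\mathcal C_k$ and set
\[
u=\chi_\alpha(D)w,\qquad v=e\cdot u,\qquad z=\widetilde\chi_\alpha(D)v .
\]
Let $w_l^*=M_lw_l$, $s^*_{k'}=b$, and $s_j^*=M_js_j$ for $j>k'$.

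\emph{Step 1: the equation is cubic.} Fix a point $(x,t)$, and freeze $n$ and $e$ at their values there. The function $\tau=s-n$ satisfies
\[
n\cdot\tau=-|\tau|^2/2,\qquad n\cdot w=-\tau\cdot w .
\]
By \eqref{lin} and the last identity in \eqref{frame},
\[
e\cdot(\partial_t-\ii\Delta)w=\sum_a\partial_a\,e\cdot(\tau\times\partial_aw+w\times\partial_a\tau).
\]
The same identity shows that every term on the right contains a component along $n$. So the right-hand side is the divergence of a trilinear expression in $(\tau,\tau,w)$, with one derivative and bounded constant coefficients.

We decompose $\tau=\sum_{j\ge k'}\tau_j$, with $\tau_{k'}=s_{\le k'}-n$ and $\tau_j=s_j$ for $j>k'$. By \eqref{low},
\[
|\tau_j(y)|+2^{-j}|\nabla\tau_j(y)|\les\langle2^k(x-y)\rangle^Cs_j^*(y).
\]
A product of $\tau_i,\tau_j,w_l$ with $k'\le i\le j$ is annihilated by $\chi_\alpha(D)$ unless
\[
\text{(I)}\ \ |l-j|\le20,\qquad\text{or}\qquad\text{(II)}\ \ l<j-20,\quad j>k',\quad i\ge j-20 .
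\]
Let $\mathcal T$ be the set of such triples, and let
\[
G=\sum_{(i,j,l)\in\mathcal T}2^{k+j}M_k(s_i^*s_j^*w_l^*),\qquad G'=\sum_{(k',j,l)\in\mathcal T}M_k(s_j^*w_l^*).
\]
We conclude that at every point
\begin{equation}\label{cubic}
|e\cdot(\partial_t-\ii\Delta)u|+2^{2k}b\,|n\cdot u|+2^kb\,|n\cdot\nabla u|\les G,\qquad|n\cdot u|\les G'.
\end{equation}

\emph{Step 2: the equation for $z$.} Now let $n$ and $e$ vary, and let $\mathbf D=\partial-\ii\A$. By \eqref{frame}, $\mathbf D(e\cdot y)=e\cdot\partial y-(e\cdot\partial n)(n\cdot y)$ for any vector field $y$. Hence $(\mathbf D_t-\ii\sum_a\mathbf D_a^2)v$ differs from $e\cdot(\partial_t-\ii\Delta)u$ by
\[
O\big((|\partial_tn|+|\Delta n|)|n\cdot u|+|\nabla n||n\cdot\nabla u|+|\nabla n|^2|u|\big).
\]
Note that $2^{2k}b^2w_k^*\les G$ and $|v|+2^{-k}|\nabla v|\les w_k^*$. So \eqref{low}, \eqref{conn}, and \eqref{cubic} give
\[
|(\partial_t-2\A_x\cdot\nabla-\ii\Delta)v|\les G+\ep^2w_k^* .
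\]
The bound on $\nabla\A_x$ in \eqref{conn} is $k$-moderate. Therefore $(A+2\A_x)\cdot\nabla v$ and $[\widetilde\chi_\alpha(D),A]\cdot\nabla v$ are $O(G+\ep^2w_k^*)$ as well, and
\[
|(\partial_t+A\cdot\nabla-\ii\Delta)z|\les G+\ep^2w_k^* .
\]
By Lemma \ref{linear}, $\|z\|_{S_k}\les\|w_k(t_0)\|_2+\|G\|_{Y_k}+\ep^2W_k$.

Since $u=\widetilde\chi_\alpha(D)u$ and $|\nabla e|\les\ep2^k$, we have $|v-z|\les\ep w_k^*$. Since $w_k$ is real, $|w_k|\le\sqrt2|e\cdot w_k|+|n\cdot w_k|$. Summing over $\alpha$, we get
\[
W_k\les\|w_k(t_0)\|_2+\ep W_k+\|G\|_{Y_k}+\|G'\|_{S_k^\theta}.
\]

\emph{Step 3: the bounds on $G$ and $G'$.} Let $\tilde c_{k'}=\ep$ and $\tilde c_j=c_j\les\ep$ for $j>k'$. Lemma \ref{bilinear} and \eqref{bj} give, for $j\ge k'$,
\begin{align*}
\|s_j^*h\|_{Y_k}&\les\tilde c_j2^{(k(d-1)-j(d+1))/2}\|h\|_2,\\
\|s_j^*w_l^*\|_2&\les\ep2^{-(j+l)/2}W_l&&\text{if }l\ge j-20,\\
\|s_j^*w_l^*\|_2&\les c_j2^{-j}2^{\kappa(l-j)}W_l&&\text{if }l\le j\text{ and }j>k'.
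\end{align*}
In case (I) we place $s_i^*w_l^*$ in $L^2$, and in case (II) we place $s_j^*w_l^*$ in $L^2$. This gives
\[
2^{k+j}\|s_i^*s_j^*w_l^*\|_{Y_k}\les
\begin{cases}
\ep\,\tilde c_j2^{(k-j)d/2}2^{(k-i)/2}W_l&\text{in case (I)},\\
\ep\,c_j2^{(k-j)(d+1)/2}2^{\kappa(l-j)}W_l&\text{in case (II)}.
\end{cases}
\]
Thus $\|G\|_{Y_k}\les\mathcal R_k$.

For a term of $G'$ in case (I), the Cauchy--Schwarz inequality gives
\[
M_k(s_j^*w_l^*)\les\tilde c_j2^{(k-j)d/2}(M_k|w_l^*|^2)^{1/2}.
\]
By \eqref{Sprop}, its $S^\theta_k$ norm is $O(\tilde c_j2^{(k-j)(d/2-\theta)}W_l)$. In case (II) we have $|j-k|\le10$ and $w_l^*\les2^{ld/2}W_l$, so the norm is $O(c_j2^{(l-j)d/2}W_l)$. Thus $\|G'\|_{S^\theta_k}\les\mathcal R_k$.
\end{proof}

\section{Proof of Theorem \ref{Main2}}\label{proof}

Let $c_k^0=2^{kd/2}\|P_ks(0)\|_2$, and assume for the moment that \eqref{boot} holds on $I$. We claim that
\begin{equation}\label{recur}
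c_k\les c_k^0+\ep\sum_{j\ge k-30}2^{(k-j)/4}c_j\qquad\text{for all }k\in\Z.
\end{equation}
For $k\ge1$ we apply Lemma \ref{nonlinear} to $w=\partial_1s,\dots,\partial_ds$, with $\theta=\theta_*$ and the homogeneous decomposition. The sum of the corresponding numbers $W_l$ is comparable to $2^{l(1-d/2)}c_l$. By \eqref{boot}, the inner sum in $\mathcal R_k$ is at most a multiple of
\[
2^{j(1-d/2)}\sum_{l\le j+20}2^{(l-j)/2}c_l\les\ep2^{j(1-d/2)},
\]
and \eqref{recur} follows. For $k\le0$, the equation $\partial_ts_k=\dv P_k(s\times\nabla s)$, the constraint $|s|=1$, and Bernstein's inequality give
\[
2^{kd/2}\|\partial_ts_k\|_{L^\infty L^2}\les2^{2k}\sum_{|j-k|\le5}c_j+2^{2k}\sum_{j>k}2^{(k-j)(d-1)}c_j^2 .
\]
In the last sum $2^{2k}c_j\le\ep$. Since $|I|\le\ep$, the claim follows from \eqref{crude}.

The sequence $(c_k)$ is bounded, by \eqref{crude} and smoothness. Also $c_k^0\le\bar c_k$ and $\sum_{j\ge k-30}2^{(k-j)/4}\bar c_j\le C_N\bar c_k$. For small $\ep$, iteration of \eqref{recur} therefore gives
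\begin{equation}\label{env}
c_k\les\bar c_k\les\ep^2\max(1,2^{-k/8}).
\end{equation}

We now remove the assumption \eqref{boot}. By \eqref{crude} and smoothness, there is $\delta>0$ such that on every interval $I'\subset I$ of length at most $\delta$, and for every $t'\in I'$,
\[
2^{kd/2}\|\mathbf 1_{I'}s_k\|_{S_k}\les2^{kd/2}\|s_k(t')\|_2+\ep^2\qquad\text{for all }k.
\]
So \eqref{boot} holds near $t=0$. If it holds on a subinterval containing $0$, then \eqref{env} holds there. By the triangle inequality, \eqref{boot} then holds on the subinterval enlarged by $\delta$. After finitely many steps we obtain \eqref{boot} and \eqref{env} on $I$. Part (a) follows from \eqref{env}, \eqref{Sprop}, and Lemma \ref{transport}.

For parts (b) and (c) we use the inhomogeneous decomposition. The sequence $(W_k)$ decreases rapidly, by \eqref{crude}. If $\theta=\theta_*$, then Young's inequality gives $\|\mathcal R_k\|_{\ell^2}\les\ep\|W_k\|_{\ell^2}$. Lemma \ref{nonlinear} then yields $\|W_k\|_{\ell^2}\les\|w(0)\|_2$, which proves (b).

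For (c) we take $\theta=\kappa=0$ and $t_0=t'$, and let $\mathcal W=\|2^{-k\sigma}W_k\|_{\ell^{q'}}$. The hypotheses and \eqref{env} give $\|2^{j(\sigma-d/2)}c_j\|_{\ell^q(j\ge-10)}\les\ep^2$. Since $\sigma>0$, the sequence $2^{-j\sigma}\sum_{l\le j+20}W_l$ has norm $O(\mathcal W)$ in $\ell^{q'}$. By H\"older's inequality,
\[
2^{-k\sigma}\mathcal R_k\les\ep\sum_{|l-k|\le30}2^{-l\sigma}W_l+\ep^22^{-k(\sigma-d/2)}\mathcal W .
\]
Our assumption on $(\sigma,q)$ says exactly that $(2^{-k(\sigma-d/2)})_{k\ge0}\in\ell^{q'}$. Lemma \ref{nonlinear} gives $\mathcal W\les\|w(t')\|_{X'}+\ep\mathcal W$, and part (c) follows. \qed

\section{Proof of Theorem \ref{Main1} (c) and (d)}\label{ill}

We may take $Q=(0,0,1)$. It suffices to treat $f=Q$. Indeed, let $s^f$ be the solution with data $f$, and let $s$ be any smooth solution on a short interval. As $|y|\to\infty$, the map $\Pi(s^f+s(\cdot-y)-Q)$ differs from $s^f+s(\cdot-y)-Q$ by $o(1)$, and solves the equation up to $o(1)$, in every $H^m$. By Lemma \ref{stab}, there are smooth solutions equal to $s^f+s(\cdot-y)-Q+o(1)$ in $H^m$.

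\begin{proof}[Proof of Theorem \ref{Main1} (c) for $\sigma=d/2$, $q>1$]
Let $0<\delta<r$, with $r$ small. The function $\vartheta=\frac\pi{2L}\sum_{j=1}^L\eta(2^jx)$ equals $\pi/2$ near the origin, and $\|\vartheta\|_X\les L^{1/q-1}$. Let $O(x)$ be the rotation about the second axis with $O(x)Q=g(x):=(\sin\vartheta,0,\cos\vartheta)$. By the proof of \eqref{moser}, we can fix $L$ so that $\|g-Q\|_X\le\delta$.

Fix a real $\chi\in C_c^\infty$ supported where $\vartheta=\pi/2$, with $\|\chi\|_2=1$. Let
\[
f^K=(\sin\beta_K,0,\cos\beta_K),\qquad\beta_K=r2^{-Kd/2}\chi(x)\cos(2^Kx_1),
\]
and let $s^K$ be the solution with $s^K(0)=f^K$. For large $K$, Theorem \ref{Main2} (a) applies on $I=[-\ep_0,0]$ with $\bar c_k\les r2^{-|k-K|/8}$. In particular $\|s^K(t)-Q\|_X\les r$. Since $O-1\in C_c^\infty$, the local $L^2$ bound in that theorem gives
\[
\|(O-1)(s^K-Q)\|_{L^2(I:X)}\le C_L\Big(\|f^K-Q\|_2+\sum_{k\ge1}2^{-k/2}\bar c_k\Big)\to0
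\]
as $K\to\infty$. So there are negative times $t_K\to0$ at which $\|(O-1)(s^K-Q)\|_X\to0$.

Let $\tilde s^K$ be the solution with $\tilde s^K(t_K)=Os^K(t_K)$. For large $K$,
\[
\|\tilde s^K(t_K)-s^K(t_K)\|_X\le2\delta .
\]
Also $\|\tilde s^K(t_K)-g\|_2=\|f^K-Q\|_2\to0$. Let $\tilde f=\tilde s^K(0)$ and $m=P_{\le K-10}\tilde f$. Then $\|\tilde f-Q\|_X\les r$, and $m\to g$ in $L^2$ by \eqref{L2lip}. Since $g=(1,0,0)$ on the support of $\chi$,
\[
2^{Kd/2}\|m\cdot P_Kf^K\|_2\to r/\sqrt2 .
\]
On the other hand, $P_K|\tilde f|^2=0$ implies
\[
2m\cdot P_K\tilde f=-2[P_K,m]\cdot(\tilde f-m)-P_K|\tilde f-m|^2 .
\]
Since $\|\nabla m\|_\infty\les r2^K$ and $\|\tilde f-m\|_2\les r2^{-Kd/2}$, we get $2^{Kd/2}\|m\cdot P_K\tilde f\|_2\les r^2$. As $|m|\les1$ and $r$ is small, it follows that $\|\tilde s^K(0)-s^K(0)\|_X\gtrsim r$ for large $K$. The constant does not depend on $\delta$, so letting $\delta\to0$ proves the claim.
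\end{proof}

For $\sigma<d/2$ we use one-dimensional multisolitons.

\begin{lemma}\label{solitons}
For every $N\ge1$ there is a smooth solution $u_N$ on $\R\times\R$ such that, for all $m$ and $R>0$,
\begin{gather}
\limsup_{t\to\infty}\|u_N(t)-Q\|^2_{H^m}\le C_mN,\label{disp}\\
\|\partial_xu_N(0)\|_2^2=16N,\qquad\int_{|x|>R}|\partial_xu_N(x,0)|^2dx\le8N/R .\label{conc}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{solitons}]
We recall the dressing construction. Let $z_j=\xi_j+\ii$, with distinct $\xi_1,\dots,\xi_N\in[0,1]$. Given nonzero $v_1,\dots,v_N\in\C^2$, define
\[
g=g_N\cdots g_1,\qquad g_j(\lambda)=1-\frac{2\ii}{\lambda-\bar z_j}\,p_j,
\]
where $p_j$ is the orthogonal projection onto the line through $(g_{j-1}\cdots g_1)(z_j)v_j$. Then $g(\bar\lambda)^*=g(\lambda)^{-1}$, $g(z_j)v_j=0$, and $\det g$ has a simple zero at $z_j$. Moreover
\begin{equation}\label{closed}
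g(\lambda)=1-\ii\sum_{j,k}\frac{v_j(G^{-1})_{jk}v_k^*}{\lambda-\bar z_k},\qquad G_{kl}=\frac{\ii\,v_k^*v_l}{z_l-\bar z_k}.
\end{equation}
Here $G$ is positive definite, being the Gram matrix of the functions $e^{\ii z_lr}v_l$ in $L^2(r>0)$. The formula holds because the product of its right-hand side with $g^{-1}$ has no poles and tends to $1$ at infinity. Thus $g$ depends smoothly on the lines $\C v_j$, and not on the order of the pairs $(z_j,v_j)$.

Let $J=\operatorname{diag}(1,-1)$, $\vartheta(\lambda)=\lambda x+2\lambda^2t$, and $v_j=e^{\ii\vartheta(z_j)J}(1,1)^{T}$. Set
\[
S=g(0)^{-1}Jg(0),\qquad\Psi(\lambda)=g(0)^{-1}g(\lambda)e^{\ii\vartheta(\lambda)J}.
\]
The coordinates of $S$ in the basis of Pauli matrices form a map $u=u_N$ into $\mathbb S^2$.

The functions $\Psi_x\Psi^{-1}$ and $\Psi_t\Psi^{-1}$ are rational in $\lambda$ and vanish at $\lambda=0$. They have no pole at $z_j$, because the kernel of $\Psi(z_j)$ is independent of $(x,t)$. By symmetry they have no pole at $\bar z_j$. At infinity they equal $\ii\lambda\Sigma+O(1)$ and $2\ii\lambda^2\Sigma+O(1)$, where $\Sigma=\Psi J\Psi^{-1}=S+O(1/\lambda)$ and $\Sigma^2=1$. Hence
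\[
\Psi_x=\ii\lambda S\Psi,\qquad\Psi_t=(2\ii\lambda^2S+\lambda V)\Psi,\qquad SV+VS=0 .
\]
The compatibility conditions are $V=SS_x$ and $\ii S_t=V_x$. They say that $\partial_tu=u\times\partial_x^2u$.

The line $\C v_j$ is within $O(e^{-2|x+4\xi_jt|})$ of a coordinate axis, and its derivatives obey the same bound. If all the lines are axes, then $g$ is diagonal and $u=Q$. So $u\in C(\R:H^\infty_Q)$. If all the lines but the $j$th are axes, then $g$ is a single factor with pole $\bar z_j$ times a diagonal matrix. In that case $u$ is a translate of the one-soliton with parameter $z_j$, rotated about $Q$. The centers $-4\xi_jt$ separate as $t\to\infty$, and the one-solitons with $\xi\in[0,1]$ are bounded in $H^m_Q$. This proves \eqref{disp}.

Write $g=1+\Gamma/\lambda+O(\lambda^{-2})$ and $P=g(0)_xg(0)^{-1}$. The equation for $\Psi_x$ reads $g_x+\ii\lambda gJ=(\ii\lambda J+P)g$. Its terms of orders $\lambda^0$ and $\lambda^{-1}$ give $P=\ii[\Gamma,J]$ and $\tr(J\Gamma_x)=\tr(P^2)/2\ii$. Since $S_x=g(0)^{-1}[J,P]g(0)$ and $P$ anticommutes with $J$, we have $|u_x|^2=-2\tr(P^2)$. Let $\varphi=\log\det G$. From \eqref{closed} and $\partial_xG_{kl}=-v_k^*Jv_l$ we get $\tr(J\Gamma)=\ii\varphi_x$. Also $\Gamma=-2\ii\sum p_j$. Therefore
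\[
|u_x|^2=4\varphi_{xx},\qquad|\varphi_x|\le2N .
\]

Now let $t=0$. The two components of the vectors $v_j$ split $G$ into positive definite matrices $G^++G^-$, with $G^+(0)=G^-(0)$ and $\det G^\pm(x)=e^{\mp2Nx}\det G^\pm(0)$. Since $\det G\ge\det G^\pm$,
\[
\varphi(x)-\varphi(0)\ge2N|x|-N\log2 .
\]
By convexity, $\pm\varphi_x(\pm R)\ge2N-N/R$. This proves \eqref{conc}.
\end{proof}

The next lemma transfers one-dimensional solutions to $\R^d$.

\begin{lemma}\label{transfer}
Assume $0<\sigma<d/2$. Let $u^1,\dots,u^L$ be smooth solutions on $\R\times\R$, let $\mu_1,\dots,\mu_L>0$, and assume that
\[
\mathcal N(t)=\Big\|2^{k\sigma}\Big(\sum_i\mu_i\|P_ku^i(t)\|_2^2\Big)^{1/2}\Big\|_{\ell^q(\Z)}
\]
is nonzero at two times $t_0\ne t_1$. Then there are arbitrarily small $t_*>0$ and smooth solutions $s$ on $\R^d\times[0,t_*]$ with
\[
\|s(0)-Q\|_X\approx\mathcal N(t_0),\qquad\|s(t_*)-Q\|_X\approx\mathcal N(t_1),
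\]
with absolute constants. For two families $u^i,\tilde u^i$ one can use the same $t_*$, and the analogous statement holds for $s-\tilde s$ and $u^i-\tilde u^i$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{transfer}]
By time reversal we may assume $t_0<t_1$. The closure of the curve $u^i(t_0)$ omits a point of $\mathbb S^2$. Stereographic projection from that point gives a smooth path $\gamma_i:[0,1]\to H^\infty_Q(\R)$ from $Q$ to $u^i(t_0)$. Choose disjoint closed balls $B_i\subset\R^{d-1}$ of measures $\mu_i$, and smooth cutoffs $0\le\chi_i\le\mathbf 1_{B_i}$. Let $U(\cdot,x',\cdot)$ be the one-dimensional solution whose value at time $t_0$ is $\gamma_i(\chi_i(x'))$ if $x'\in B_i$, and $Q$ otherwise. By Lemma \ref{stab}, $U\in C^1([t_0,t_1]:H^\infty_Q(\R^d))$.

The solutions with data on the paths $\gamma_i$ are bounded in $H_Q^{m_0}$ on $[t_0,t_1]$. So we can fix the cutoffs so close to $\mathbf 1_{B_i}$ that
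\[
\mathcal N_U(t)=\big\|2^{k\sigma}\|\eta_k(D_1,0)U(t)\|_2\big\|_{\ell^q(\Z)}
\]
is within a factor $2$ of $\mathcal N(t)$ at $t_0$ and $t_1$.

The map $U$ solves $\partial_tU=U\times\LL U$ up to an error $O(h^2)$ in $H^{m_0}$. By Lemma \ref{stab}, the exact solution $U_h$ with the same data exists on $[t_0,t_1]$ for small $h$, and $U_h\to U$ in $H^{m_0}$ as $h\to0$. Let $\lambda=2^n$, and define $h$ by $h^{d-1}=\lambda^{2\sigma-d}$. Since $\sigma<d/2$, $h\to0$ as $n\to\infty$. The map
\[
s(x,t)=U_h(\lambda x_1,\lambda hx',t_0+\lambda^2t)
\]
solves \eqref{SM} up to the time $t_*=(t_1-t_0)/\lambda^2$. At corresponding times, $\|s-Q\|_2=O(\lambda^{-\sigma})$ and
\[
2^{(k+n)\sigma}\|P_{k+n}s\|_2=2^{k\sigma}\|\eta_k(D_1,hD')U_h\|_2 .
\]
By dominated convergence, $\|s-Q\|_X\to\mathcal N_U$ as $n\to\infty$. The same computation applies to differences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1} (c) for $\sigma<d/2$]
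Take the one-solitons with parameters $\ii$ and $\delta+\ii$. Their distance at $t=0$ tends to $0$ with $\delta$, in every $H^m$. Their speeds differ, so they separate as $t\to\infty$. We apply Lemma \ref{transfer} with $L=1$, $t_0=0$, $t_1$ large, and $\mu_1$ a small multiple of $r^2$. Letting $\delta\to0$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1} (d)]
In Lemma \ref{transfer} we may exchange $t_0$ and $t_1$, and multiply the weights by a common factor. So it suffices to find families for which $\mathcal N(0)/\mathcal N(t)$ is arbitrarily small or arbitrarily large. We use solutions $u_{N_1},\dots,u_{N_L}$ from Lemma \ref{solitons}, with weights $\mu_i=1/N_i$. By \eqref{disp} and energy conservation, $\mathcal N(t)\approx L^{1/2}$ for all large $t$.

Let $y^N_k=N^{-1/2}2^k\|P_ku_N(0)\|_2$. By \eqref{conc}, \eqref{disp}, and mass conservation,
\[
\|y^N\|_{\ell^2}\approx1,\qquad y^N_k\les\min(1,2^k).
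\]
We split $\partial_xu_N(0)$ with the cutoff $\eta(x/R)$, $R\ge1$. On the inner part we integrate by parts and use $|u_N|=1$, and on the outer part we use \eqref{conc}. This gives $y^N_k\les(1+2^k)(R/N)^{1/2}+R^{-1/2}$. Hence
\[
\lim_{N\to\infty}y_k^N=0\qquad\text{for every }k.
\]

If $\sigma\neq1$ we take $L=1$, so that $\mathcal N(0)=\|2^{k(\sigma-1)}y^N_k\|_{\ell^q}$. For $\sigma<1$ this tends to $0$ as $N\to\infty$, by dominated convergence. For $\sigma>1$ it tends to infinity, since otherwise dominated convergence would give $\|y^N\|_{\ell^2}\to0$ along a subsequence.

Finally let $\sigma=1$ and $q\neq2$. Each $y^N$ belongs to $\ell^1$, and $\sum_{k\le K}y^N_k\to0$ for every $K$. So we can choose $N_1\ll\dots\ll N_L$ such that the sequences $y^{N_i}$ have disjoint supports, up to errors that are arbitrarily small in $\ell^1$. Then $\mathcal N(0)\les L^{1/q}$ if $q>2$, and $\mathcal N(0)\gtrsim L^{1/q}$ if $q<2$. Letting $L\to\infty$ completes the proof.
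\end{proof}

\end{document}
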